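# On the Point Spectrum of 3D Schrödinger and Pauli Operators in a Periodic Magnetic Field (nonzero flux)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger and Pauli operators in $\mathbb R^3$ with periodic magnetic field and periodic electric potential. For zero mean field the spectrum is absolutely continuous, by Thomas (1973) and Sobolev (1999). Variable fields with nonzero mean were treated by Filonov and Sobolev (2015), assuming reflection symmetry and rational flux. **We prove that there are no eigenvalues for any smooth periodic field whose mean has a Diophantine direction.** No symmetry or smallness is required, and the excluded directions form a set of Hausdorff dimension one. For rational flux we prove absolute continuity under an explicit condition of one flux quantum. For each given oscillating part of the field, this condition holds along a set of lattice directions of density one. The remaining directions are not settled.

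## 1. Introduction. Periodic Magnetic Fields and the Problem of Localized States

A charged particle in $\mathbb R^3$ is described, in suitable units, by the operator
$$H=(-i\nabla-A)^2+V,\qquad \operatorname{curl}A=B, \tag{1}$$
acting in $L^2(\mathbb R^3;\mathbb C^n)$. Here $V$ is a bounded measurable function with Hermitian matrix values. The case $n=1$ is the Schrödinger operator. The case $n=2$, $V=U-\sigma\cdot B$, is the Pauli operator. The field $B$ is real, smooth, divergence free and periodic with respect to a lattice $\Gamma$:
$$B(x)=B_0+\sum_{m\in\Gamma^*\setminus0}B_me^{im\cdot x},\qquad m\cdot B_m=0 .$$
The flux is called *rational* if the flux of $B_0$ through every lattice parallelogram belongs to $2\pi\mathbb Q$. In that case $B_0$ is parallel to a lattice vector.

Let $V$ be periodic and $B_0=0$, so that $A$ can be taken periodic. Then the spectrum is absolutely continuous. This was proved by Thomas [T] for $A=0$, by Birman and Suslina [BS] in the plane, and by Sobolev [S] in higher dimensions. Danilov [D] weakened the regularity assumptions.

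For $B_0\ne0$ the planar statement is false. The Pauli operator then has infinitely many square integrable zero modes of the form $e^{-\Phi}\cdot(\text{entire function})$, see [AC, DN]. In three dimensions the particle can move along the mean field, so one may expect these states to disappear. However, certain decaying fields do bind zero modes in $\mathbb R^3$ [LY], and the periodic theory does not apply directly when $A$ grows linearly.

Filonov and Sobolev [FS1] state the case of a periodic field $B$ as an open question. They prove absolute continuity for operators with rational flux that are symmetric under reflection in a plane orthogonal to $B_0$. They leave irrational flux untreated. We know of no earlier theorem for large variable fields of nonzero mean without such a symmetry.

For rational flux and periodic $V$, the operator $H$ is a direct integral of an analytic family with compact resolvent, so it has no singular continuous spectrum [G, FS2]. Absolute continuity is then equivalent to the absence of eigenvalues.

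**We prove the absence of eigenvalues for almost every mean field, with arbitrary oscillating part and arbitrary periodic potential.** Write $B_0=b\nu$, $|\nu|=1$. The average of $B$ along the straight lines of direction $\nu$ is
$$\bar B(x)=B_0+\sum_{m\ne0,\ m\cdot\nu=0}B_me^{im\cdot x}.$$

**Definition.** The field has *no shear* if $\bar B(x)$ is parallel to $\nu$ for all $x$. The direction $\nu$ is *regular* for $B$ if
$$\sum_{m\cdot\nu\neq0}|B_m|\,\big(|m|+|m\cdot\nu|^{-1}\big)^N<\infty\qquad\text{for all }N. \tag{2}$$

Suppose that $\nu$ is Diophantine, i.e. $|m\cdot\nu|\ge c|m|^{-\tau}$ for some $c,\tau>0$ and all $m\in\Gamma^*\setminus0$. Then every smooth periodic field has no shear, and $\nu$ is regular for it. Lattice directions are also regular for every field.

**Theorem 1.** *Let $\nu$ be regular and let $B$ have no shear. Let $V$ be any bounded potential and $I$ a bounded interval. There is a constant $C$ such that*
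$$\operatorname{Tr}\big(1_Q\,1_{[E-\varepsilon,E+\varepsilon]}(H)\,1_Q\big)\le \frac{CR^3}{(\log 1/\varepsilon)^{1/4}} \tag{3}$$
*for all $E\in I$, all $0<\varepsilon\le1/2$ and all balls $Q$ of radius $R\ge1/\varepsilon$. If $V$ is $\Gamma$-periodic, then $H$ has no eigenvalues.*

**Theorem 2.** *Let $B_0$ be parallel to a primitive vector $\gamma\in\Gamma$, and let $V$ be $\Gamma$-periodic. Suppose that the flux of $B$ through every parallelogram having $\gamma$ as a side is less than $2\pi$ in absolute value. Then $H$ has no eigenvalues, for any strength $b$. If the flux is rational, the spectrum is purely absolutely continuous.*

**Corollary.** *Fix the oscillating part $B-B_0$. The following hold for every periodic $V$.*

*a) $H$ has no eigenvalues if the direction of $B_0$ lies outside a set of Hausdorff dimension one. This set depends only on $\Gamma$.*

*b) Let $\eta>0$. For all but $O(R^{2+\eta})$ primitive vectors $\gamma$ with $|\gamma|\le R$, the spectrum is absolutely continuous at every rational flux with $B_0\parallel\gamma$. (The total number of such vectors is of order $R^3$.)*

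*c) If $B$ is a trigonometric polynomial, $H$ has no eigenvalues for all $B_0$ outside finitely many planes. For these $B_0$ the spectrum is absolutely continuous whenever the flux is rational.*

By squaring, the same results exclude eigenvalues of the Weyl–Dirac operator $\sigma\cdot(-i\nabla-A)$, and in particular its zero modes.

Two questions are left open. We do not treat directions covered by neither theorem, apart from a weaker statement in the Appendix. For irrational flux we do not exclude singular continuous spectrum.

The proofs use several known ideas. The non-unitary factor $e^{\Phi}$ is that of Aharonov and Casher [AC]. Pseudodifferential versions of it appear in [NSU] and [S]. Counting linear conditions against a Carleman estimate is the strategy of Bourgain and Klein [BKl], who treat $B=0$. The underlying exponent $4/3$ goes back to [M, BKe]. Theorem 2 uses the complex quasimomentum of [T], and its hypothesis is akin to the condition in [D] on the averaged vector potential.

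The additional step made here is a factorization of $H$ along $B_0$. It keeps the unbounded part of $A$ inside one self-adjoint operator and removes the oscillating part. Combined with a periodic Carleman weight, it needs no Bloch decomposition.

## 2. Factorization along the Mean Field. The Cauchy–Riemann Equation on Vertical Planes

In this section $\nu$ is any regular direction. Take positively oriented orthonormal coordinates $x=(y,s)\in\mathbb R^2\times\mathbb R$ with $s=x\cdot\nu$, and write $m=(\mu,m_3)$. Constants $C$ may depend on $B$, $n$, $\|V\|_\infty$ and $I$, and $E$ always lies in $I$.

**The gauge.** Put
$$\big(A^0(y),h(y)\big)=\tfrac12B_0\times x+\sum_{m\neq0,\ m_3=0}\frac{i\,m\times B_m}{|m|^2}e^{im\cdot x},$$
$$\big(a(x),0\big)=\sum_{m_3\ne0}\frac{B_m\times\nu}{im_3}e^{im\cdot x}.$$
Since $m\cdot B_m=0$, the potential $A=(A^0+a,h)$ has curl $B$. The functions $a$, $h$ and $\beta=\partial_1A^0_2-\partial_2A_1^0$ are real, smooth and $\Gamma$-periodic. For $a$ this follows from (2).

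We have $\bar B=(\partial_2h,-\partial_1h,\beta)$ and $h$ has mean zero. So **the absence of shear means that $h=0$.** If $\gamma=\ell\nu\in\Gamma$, Stokes' formula shows that the flux through the parallelogram with vertices $x,\ x+\gamma,\ x'+\gamma,\ x'$ is $\ell\,(h(x)-h(x'))$. Thus the hypothesis of Theorem 2 reads
$$\max h-\min h<2\pi/\ell. \tag{4}$$

With $\Pi=-i\nabla_y-A^0$ and $\mathcal D=\partial_s-ih$, the operator becomes
$$H=-\mathcal D^2+(\Pi-a)^2+V. \tag{5}$$
Let $\nabla_0=(i\Pi_1,i\Pi_2,\partial_s)$. The commutators of its components are bounded with all their derivatives. Integration by parts therefore shows that the graph norm of $H$ is equivalent to $\|u\|+\|\nabla_0u\|+\|\nabla_0^2u\|$. The domain of $H$ consists of the functions for which this norm is finite.

The magnetic translations
$$U_gu(x)=e^{-\frac i2(B_0\times g)\cdot x}u(x+g),\qquad g\in\Gamma,$$
commute with $\partial_s$. They commute with $H$ when $V$ is periodic.

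**Example 1.** Let $B$ be symmetric under the reflection $s\mapsto-s$, as in [FS1]. Its first two components are odd in $s$, so $h=0$. Thus for smooth fields and the Euclidean metric the symmetric case is contained in Theorem 2, now with arbitrary $b$ and with no symmetry of $V$. (The paper [FS1] also allows variable metrics and less regular coefficients, which we do not.)

**The transversal calculus.** For an integer $k\ge0$, let $\mathcal H^k$ be the space of functions on $\mathbb R^2$ with $\Pi^\alpha u\in L^2$ for $|\alpha|\le k$. Let $\mathcal H^{-k}$ be its dual. The norms are denoted by $\|\cdot\|_k$. The symbol $O_r$ stands for any family of operators that is bounded from $\mathcal H^k$ to $\mathcal H^{k-r}$ for every $k\in\mathbb Z$, uniformly in $s$.

Put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Let $S^r$ be the class of symbols with $|\partial_y^\alpha\partial_\xi^{\alpha'}p|\le C_{\alpha\alpha'}\langle\xi\rangle^{r-|\alpha'|}$. Let $\operatorname{Op}$ be the magnetic Weyl quantization with potential $A^0$. It satisfies $\operatorname{Op}(\xi_j)=\Pi_j$, and it sends functions of $y$ to multiplication operators.

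The field $\beta$ is bounded with all derivatives, so the following results of [IMP, §§2–5] apply. The bounds depend on finitely many seminorms of the symbols.

- If $p\in S^r$, then $\operatorname{Op}(p)=O_r$.
- If $p\in S^r$ and $q\in S^{r'}$, then
$$\operatorname{Op}(p)\operatorname{Op}(q)=\operatorname{Op}\Big(pq-\tfrac i2(\nabla_\xi p\cdot\nabla_yq-\nabla_yp\cdot\nabla_\xi q)\Big)+O_{r+r'-2}. \tag{6}$$
(The field $\beta$ enters only the remainder.)
- The operator $\Lambda_1=\operatorname{Op}\langle\xi\rangle$ is self-adjoint and bounded below. By ellipticity, the domain of $\Lambda_1^k$ is $\mathcal H^k$.

Define $\Lambda=\max(\Lambda_1,1)$ by the spectral theorem. Then $\Lambda\ge1$, the difference $\Lambda-\Lambda_1$ is $O_r$ for every $r$, and $\|\Lambda^k\cdot\|$ is an equivalent norm on $\mathcal H^k$.

**The first order system.** Put
$$\omega=\xi/\langle\xi\rangle,\qquad J=\operatorname{Op}(a\cdot\omega),\qquad G=\operatorname{Op}\big(a\cdot\omega/\langle\xi\rangle\big),\qquad M=\Lambda e^{-G}.$$
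Exponentials of bounded operators are defined by their power series in each $\mathcal H^k$. The operator $M$ is invertible, and $M^{-1}=O_{-1}$. Since $G=O_{-1}$, we have $e^{-G}=1-G+O_{-2}$. Hence (6) gives
$$M=\Lambda-J+O_{-1},\qquad M^2=(\Pi-a)^2+O_0,\qquad[\mathcal D,M]=O_0. \tag{7}$$

Let $u,\ \partial_su,\ \partial_s^2u$ be locally square integrable in $s$, with values in $\mathcal H^2,\ \mathcal H^1,\ \mathcal H^0$ respectively. Put $f=(H-E)u$ and $u_\pm=Mu\pm\mathcal Du$. By (5) and (7),
$$\mathcal Du_\pm=\pm Mu_\pm+[\mathcal D,M]u\pm(\mathcal D^2-M^2)u=\pm Mu_\pm+W_\pm u\mp f, \tag{8}$$
where the operators $W_\pm(s)$ are uniformly bounded in $L^2(\mathbb R^2)$.

**Removal of the oscillating part.** To replace $M$ by $\Lambda$ in (8), we solve
$$(\partial_s\pm i\omega\cdot\nabla_y)\Phi_\pm=\pm\,a\cdot\omega . \tag{9}$$
For $|\omega|=1$ this is the inhomogeneous Cauchy–Riemann equation on the planes spanned by $\omega$ and $\nu$. The mean flux through these planes is zero, because they contain $B_0$.

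Let $a_m$ be the Fourier coefficients of $a$. A solution is
$$\Phi_\pm=\pm\sum_{m_3\ne0}\frac{a_m\cdot\omega}{im_3\mp\mu\cdot\omega}\,e^{im\cdot x}.$$
Each denominator has modulus at least $|m_3|$. By (2), the sum is bounded with all derivatives in $x$ and in $\omega$, $|\omega|\le1$. So $\Phi_\pm$ and its $s$-derivatives lie in $S^0$, uniformly in $s$. Put
$$F_\pm=\operatorname{Op}(\Phi_\pm),\qquad T_\pm=e^{F_\pm}.$$
Both $T_\pm$ and $T_\pm^{-1}$ are $O_0$.

Consider the derivations $\mathrm d_\pm X=[\partial_s,X]\mp[\Lambda,X]$. By (6) and (9),
$$\mathrm d_\pm F_\pm=\pm J+O_{-1},\qquad[J,F_\pm]=O_{-1},\qquad[h,F_\pm]=O_{-1}.$$
For a derivation $\mathrm d$ one has $\mathrm d(e^{F})=\int_0^1e^{tF}(\mathrm dF)e^{(1-t)F}dt$. Applied to the commutators with $J$ and $h$, this gives $[J,e^{tF_\pm}]=O_{-1}$, uniformly in $0\le t\le1$, and $[h,T_\pm]=O_{-1}$. Applied to $\mathrm d_\pm$, it then gives $\mathrm d_\pm T_\pm=\pm T_\pm J+O_{-1}$. Together with (7), this yields
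$$[\mathcal D,T_\pm]\pm T_\pm M=\pm\Lambda T_\pm+O_{-1}.$$
By (8), the functions $v_\pm=T_\pm u_\pm$ therefore satisfy
$$\mathcal Dv_\pm=\pm\Lambda v_\pm+O_{-1}u_\pm+T_\pm(W_\pm u\mp f).$$
Also $u=\frac12M^{-1}(u_++u_-)$ and $\mathcal Du=\frac12(u_+-u_-)$. Write $v=(v_+,v_-)$ and $\mathcal L=\Lambda\oplus(-\Lambda)$. We have proved:

**Proposition 1.** *For almost every $s$, in the norms of $L^2(\mathbb R^2)$,*
$$C^{-1}\|\mathcal L^kv\|\le\|u\|_{k+1}+\|\mathcal Du\|_k\le C\|\mathcal L^kv\|,\qquad k=-1,0,1, \tag{10}$$
$$\|\mathcal Dv-\mathcal Lv\|\le C_0\big(\|\mathcal L^{-1}v\|+\|f\|\big). \tag{11}$$
*The operator $\mathcal L$ is self-adjoint and independent of $s$, and $|\mathcal L|\ge1$. If $\ell\nu\in\Gamma$, the map $(u,\mathcal Du)\mapsto v$ is $\ell$-periodic in $s$.*

**Thus the oscillating field, whatever its size, leaves only a perturbation of order $-1$ and the shear $h$.**

## 3. Absence of Eigenvalues

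### 3.1. Fields without shear. The density of states

Here $h=0$, so $\mathcal D=\partial_s$. We denote this derivative by a prime. We shall show that a small number of linear conditions per unit volume prevents a function from being a good approximate eigenfunction.

Let $q$ be a cube of side $\delta$ with edges parallel to the axes. Since $\beta$ is bounded, there is a real function $\vartheta_q(y)$ with $|A^0-\nabla\vartheta_q|\le C\delta$ on $q$. If $\int_qe^{-i\vartheta_q}\psi=0$, the Poincaré inequality gives
$$\|\psi\|_{L^2(q)}\le C\delta\big(\|\nabla_0\psi\|_{L^2(q)}+\delta\|\psi\|_{L^2(q)}\big).$$
For $\delta\le\delta_0$ the last term can be absorbed.

**Definition.** A function $u$ is *balanced* on $q$ if $\int_qe^{-i\vartheta_q}\psi=0$ for $\psi=u$ and for the three components $\psi$ of $\nabla_0u$.

These are $4n$ linear conditions. For $\delta\le\delta_0$ they imply
$$\|u\|_{L^2(q)}\le C\delta\|\nabla_0u\|_{L^2(q)},\qquad\|\nabla_0u\|_{L^2(q)}\le C\delta\|\nabla_0^2u\|_{L^2(q)}. \tag{12}$$

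**The weight.** Put $c_0=2C_0$ and $K=c_0^2\big(1+(1+c_0)^2\big)$. Then
$$(\lambda+p)^2+\frac K{1+p^2}\ge\frac{c_0^2}{\lambda^2}\qquad\text{for real }p,\lambda\text{ with }|\lambda|\ge1. \tag{13}$$
This is clear if $|\lambda+p|\ge c_0$. Otherwise $|p|\le(1+c_0)|\lambda|$, and the second term suffices.

Let $\rho$ be large and put $s_0=(\rho+\rho^3/3)/K$. Define $p(s)$ on $[-s_0,s_0]$ by $p+p^3/3=Ks$. There it increases from $-\rho$ to $\rho$, with $p'=K/(1+p^2)$. On $[s_0,s_0+2/\rho]$ let it return linearly to $-\rho$, so that $p'=-\rho^2$. Extend $p$ periodically.

The function $p$ has mean zero, so its primitive $\varphi$ is periodic, and $\max\varphi-\min\varphi\le C\rho^4$. Let $S$ be the union of the intervals on which $p'=-\rho^2$. On each of them $\varphi$ varies by $1/2$.

The set $\mathbb R^2\times S$ consists of layers of thickness $2/\rho$, whose mutual distance is of order $\rho^3$. Tile them by cubes of side $\delta=2/(n_0\rho)$. The integer $n_0$ will be fixed below, independently of $\rho$.

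**Proposition 2.** *Let $\rho$ be sufficiently large. If $u$ belongs to the domain of $H$ and is balanced on all these cubes, then*
$$\|u\|_{L^2(\mathbb R^3)}\le e^{C_1\rho^4}\|(H-E)u\|_{L^2(\mathbb R^3)}. \tag{14}$$

*Proof.* Put $w=e^\varphi v$ and $g=e^\varphi f$. Then $w\in L^2(\mathbb R;\mathcal H^1)$ and $w'\in L^2(\mathbb R;\mathcal H^0)$. Also $e^\varphi(v'-\mathcal Lv)=w'-(\mathcal L+p)w$. Since $\mathcal L$ is self-adjoint and independent of $s$, integration by parts gives
$$\int\|w'-(\mathcal L+p)w\|^2ds=\int\Big(\|w'\|^2+\|(\mathcal L+p)w\|^2+p'\|w\|^2\Big)ds .$$
We bound the left side by (11). On the right we drop $\|w'\|^2$ and use the spectral theorem. Outside $S$ we apply (13). On $S$ we apply $(\lambda+p)^2-\rho^2\ge\lambda^2/2-2\rho^2$. The result is
$$c_0^2\int_{\mathbb R\setminus S}\|\mathcal L^{-1}w\|^2+\int_S\Big(\tfrac12\|\mathcal Lw\|^2-2\rho^2\|w\|^2\Big)\le2C_0^2\int_{\mathbb R}\Big(\|\mathcal L^{-1}w\|^2+\|g\|^2\Big). \tag{15}$$

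Let $S_j$ be one interval of $S$. Sum (12) over the cubes of the corresponding layer. By (5) we have $\|u''\|\le C\|u\|_2+\|f\|$. Using also (10), we get
$$\int_{S_j}\|v\|^2\le C\delta^2\int_{S_j}\Big(\|u\|_2^2+\|u'\|_1^2+\|u''\|^2\Big)\le C\delta^2\int_{S_j}\Big(\|\mathcal Lv\|^2+\|f\|^2\Big).$$
The weight $e^\varphi$ varies on $S_j$ by a bounded factor, and $\rho\delta=2/n_0$. So we can fix $n_0$ such that
$$3\rho^2\int_S\|w\|^2\le\tfrac12\int_S\Big(\|\mathcal Lw\|^2+\|g\|^2\Big).$$
For $\rho\ge c_0$, the integral over $S$ in (15) is then at least
$$c_0^2\int_S\|\mathcal L^{-1}w\|^2-\tfrac12\int_S\|g\|^2 .$$
Since $c_0^2=4C_0^2$, it follows that $\int\|\mathcal L^{-1}w\|^2\le C\int\|g\|^2$. Now (10) with $k=-1$ and the bound on the oscillation of $\varphi$ give (14). ∎

**Proof of Theorem 1.** Let $P=1_{[E-\varepsilon,E+\varepsilon]}(H)$. Choose a smooth function $0\le\chi\le1$ that equals 1 on $Q$ and is supported in the concentric ball $2Q$, with first and second derivatives bounded by $C/R$. For $\psi\in\operatorname{Ran}P$, since $R\ge1/\varepsilon$,
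$$\|\nabla_0^2(\chi\psi)\|\le C\|\psi\|,\qquad\|(H-E)\chi\psi\|\le C\varepsilon\|\psi\|. \tag{16}$$
Let $1\ge\sigma_1\ge\sigma_2\ge\dots$ be the singular values of $\chi P$. The trace in (3) is at most $\sum\sigma_j^2$. We estimate $\sigma_j$ in two ways by the min–max principle.

First tile all of $\mathbb R^3$ by cubes of any side $\delta\le\delta_0$. Requiring $\chi\psi$ to be balanced on all of them imposes at most $CR^3\delta^{-3}$ conditions on $\psi$. Under these conditions, (12) and (16) give $\|\chi\psi\|\le C\delta^2\|\psi\|$. Varying $\delta$, we obtain
$$\sigma_j\le C(R^3/j)^{2/3}\qquad\text{for all }j. \tag{17}$$
This already proves (3) for $\varepsilon$ bounded away from zero.

Now let $\varepsilon$ be small, and define $\rho$ by $e^{C_1\rho^4}=\varepsilon^{-1/2}$. Then $R\ge\rho^3$. The ball $2Q$ meets at most $CR/\rho^3$ of the layers, and at most $CR^2\rho^2$ cubes in each layer. So the hypothesis of Proposition 2 for $u=\chi\psi$ amounts to at most $CR^3/\rho$ conditions. By (14) and (16),
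$$\sigma_j\le C\varepsilon^{1/2}\qquad\text{for }j>CR^3/\rho. \tag{18}$$

Use $\sigma_j\le1$ for $j\le CR^3/\rho$, then (18) up to $j=R^3\rho^3$, and (17) beyond that. This gives
$$\sum_j\sigma_j^2\le CR^3\big(\rho^{-1}+\varepsilon\rho^3+\rho^{-1}\big)\le CR^3/\rho,$$
which is (3).

Finally, let $V$ be periodic and let $P_E$ be the projection onto $\ker(H-E)$. It commutes with the magnetic translations, so $\operatorname{Tr}(1_\Omega P_E1_\Omega)$ is the same for all lattice cells $\Omega$. A large ball contains at least $cR^3$ cells. By (3), this trace is at most $C(\log1/\varepsilon)^{-1/4}$ for every $\varepsilon$. Hence $P_E=0$. ∎

### 3.2. Lattice directions. Fields with shear below one flux quantum

Now $\gamma=\ell\nu\in\Gamma$, the potential $V$ is periodic, and (4) holds. The gauge of Section 2 is $\ell$-periodic in $s$. So $H$ is the direct integral over $0\le z<2\pi/\ell$ of the operators
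$$H(z)=e^{-izs}He^{izs}=H(0)+2z(-i\partial_s-h)+z^2$$
on the cylinder $Z=\mathbb R^3/\mathbb Z\gamma$. We use the same formula, with the same domain, for complex $z$. By (4), there are $\kappa\in\mathbb R$ and $c>0$ with
$$c\le\kappa-h\le2\pi/\ell-c .$$

**Proposition 3.** *For $z=\kappa+i\rho$ with $\rho$ large, and all $\tilde u$ in the domain of $H(0)$,*
$$\rho\,\|\tilde u\|_{L^2(Z)}\le C\|(H(z)-E)\tilde u\|_{L^2(Z)}. \tag{19}$$

*Proof.* Apply Proposition 1 to $u=e^{izs}\tilde u$. Then $v=e^{izs}w$, where $w$ is $\ell$-periodic. Put
$$g=e^{-izs}(\mathcal D-\mathcal L)v=w'+i(\kappa-h)w-(\mathcal L+\rho)w .$$
In terms of Fourier coefficients in $s$,
$$g_j=i(t_j-h)w_j-(\mathcal L+\rho)w_j,\qquad t_j=\kappa+2\pi j/\ell .$$
For each $j$, the function $t_j-h$ has constant sign and modulus at least $c$. Taking the imaginary part of the scalar product with $w_j$ gives $c\|w_j\|\le\|g_j\|$. Next,
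$$\|(\mathcal L+\rho)w_j\|\le\|(\mathcal L+\rho-it_j)w_j\|\le\|g_j\|+\|h\|_\infty\|w_j\|\le C\|g_j\| .$$
Since $\rho\mathcal L^{-1}=\mathcal L^{-1}(\mathcal L+\rho)-1$, we get $\rho\|\mathcal L^{-1}w\|\le C\|g\|$ in $L^2(Z)$.

On the other hand, (11) gives
$$\|g\|\le C_0\big(\|\mathcal L^{-1}w\|+\|(H(z)-E)\tilde u\|\big).$$
For large $\rho$ the first term can be absorbed. Finally, $\|\tilde u\|\le C\|\mathcal L^{-1}w\|$ by (10). ∎

**Proof of Theorem 2.** The cylinder is not compact, and for irrational flux there is no further Bloch decomposition. We replace the analytic Fredholm theorem by the subharmonicity of the logarithm of the Fuglede–Kadison determinant (cf. [Br]).

Let $\mathcal M$ be the algebra of bounded operators in $L^2(Z;\mathbb C^n)$ commuting with all $U_g$. Let $\Omega$ be a lattice cell. The formula $\operatorname{tr}X=\operatorname{Tr}(1_\Omega X1_\Omega)$, $X\ge0$, defines a faithful normal trace on $\mathcal M$, as in [At]. All the operators $H(z)$ commute with the $U_g$.

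Fix $E$ and a point $z_0$ at which (19) holds. Take a disc $\mathcal U$ containing $z_0$ and the segment $[0,2\pi/\ell]$. For large $t$ put
$$\Theta=1_{(-\infty,t]}(H(0)),\qquad Y=(t-H(0))\Theta,\qquad X(z)=H(z)-E+Y .$$
The projection $\Theta$ maps $L^2(Z)$ boundedly into the Sobolev space $H^2(\Omega)$. In dimension three the embedding $H^2(\Omega)\subset L^2(\Omega)$ is Hilbert–Schmidt. So $\operatorname{tr}\Theta<\infty$.

We have $X(z)=\max(H(0),t)+\big(H(z)-H(0)-E\big)$, and the term in brackets has first order. Therefore
$$\big\|\big(H(z)-H(0)-E\big)\max(H(0),t)^{-1}\big\|=O(t^{-1/2})$$
uniformly in $\mathcal U$. Fix $t$ so large that $X(z)$ is invertible throughout $\mathcal U$. Then
$$H(z)-E=\big(1-YX(z)^{-1}\big)X(z).$$

The kernel of the first factor lies in $\operatorname{Ran}\Theta$. On this subspace the first factor acts as
$$N(z)=\Theta-YX(z)^{-1}\Theta ,$$
which is a holomorphic function with values in the finite algebra $\Theta\mathcal M\Theta$. Thus $E$ is an eigenvalue of $H(z)$ exactly when $N(z)$ has a kernel in $\operatorname{Ran}\Theta$. By (19), $N(z_0)$ is bounded below on $\operatorname{Ran}\Theta$.

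For $\eta>0$, differentiation in this algebra gives
$$\partial_z\partial_{\bar z}\operatorname{tr}\log(N^*N+\eta)=\eta\operatorname{tr}\Big[(N^*N+\eta)^{-1}(\partial_zN)^*(NN^*+\eta)^{-1}\partial_zN\Big]\ge0 .$$
Let $\eta\downarrow0$. The decreasing limit $\operatorname{tr}\log N^*N$ is finite at $z_0$, so it is subharmonic in $\mathcal U$. It equals $-\infty$ wherever $N(z)$ has a kernel, because the trace is faithful.

The set on which a subharmonic function equals $-\infty$ is polar, and so has zero length on the real axis. Hence, for almost every $z\in[0,2\pi/\ell]$, the number $E$ is not an eigenvalue of $H(z)$. Therefore it is not an eigenvalue of $H$. For rational flux, absolute continuity follows from the absence of singular continuous spectrum recalled in Section 1. ∎

**Example 2.** Let $\Gamma=(2\pi\mathbb Z)^3$ and
$$B=B_0+\alpha\,(\sin x_3+\cos x_2,\ \sin x_1+\cos x_3,\ \sin x_2+\cos x_1).$$
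The oscillating part equals its own curl, so for $\alpha\ne0$ it has no reflection symmetry. Its frequencies are the coordinate vectors and their negatives.

If all three components of $B_0$ are nonzero, Theorem 1 excludes eigenvalues for every $\alpha$ and every periodic $V$. If moreover $2\pi B_0\in\mathbb Q^3$, the spectrum is absolutely continuous.

If $B_0$ points along the third axis, then $h=\alpha(\sin x_2+\cos x_1)$ and $\ell=2\pi$. Theorem 2 applies for $|\alpha|<1/4$. For larger $\alpha$ the functions $t_j-h$ cannot all have constant sign, and the proof of Proposition 3 breaks down.

**Conjecture.** *For smooth periodic $B$ and bounded periodic $V$, the operator (1) has no eigenvalues, whatever the mean field.*

## 4. Appendix: The Size of the Exceptional Sets

We first derive the Corollary.

**a)** Fix $\tau>0$. A non-Diophantine direction satisfies $|m\cdot\nu|<|m|^{-\tau}$ for infinitely many $m\in\Gamma^*$. For a given $m$, this inequality defines a band on the sphere. The band is covered by $O(|m|^{\tau+1})$ discs of radius $|m|^{-\tau-1}$. The series $\sum_m|m|^{(\tau+1)(1-d)}$ converges for $d>1+3/(\tau+1)$.

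Letting $\tau\to\infty$, we see that the non-Diophantine directions have Hausdorff dimension at most one. They include great circles, so the dimension equals one. Theorem 1 applies to all other directions.

**b)** For the direction of $\gamma$ we have
$$\ell\,(\max h-\min h)\le2|\gamma|\sum_{m\ne0,\ m\cdot\gamma=0}|B_m|/|m| .$$
Suppose that $|\gamma|\le R$ and that $\gamma$ is orthogonal to no nonzero $m\in\Gamma^*$ with $|m|\le R^{\eta/3}$. Since $B$ is smooth, the right side tends to zero as $R\to\infty$, uniformly in such $\gamma$. So (4) holds for large $R$, and Theorem 2 applies.

The remaining $\gamma$ lie in $O(R^\eta)$ planes. Each plane contains $O(R^2)$ of them.

**c)** Let $B_0\cdot m\ne0$ for the finitely many $m\ne0$ with $B_m\ne0$. Then $\bar B=B_0$, and the sum (2) is finite. Theorem 1 applies.

**The remaining rational fluxes.** Here a standard perturbation argument gives a weaker statement. Let the flux be rational, and let $H_t$ have the field $B_0+t(B-B_0)$ and a periodic potential $V_0+tV_1$. *Then $H_t$ is absolutely continuous for all real $t$ outside a countable set.*

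Indeed, a number is an eigenvalue of $H_t$ exactly when it is an eigenvalue of every magnetic Bloch fibre $H_t(k)$. This follows from the analytic Fredholm theorem. For fixed $k$, the eigenvalues $E_j(t,k)$ can be chosen real analytic in $t$ [K, Theorem VII.3.9].

By Theorem 2, $H_0$ has no eigenvalues. So for each $j$ there is $k_j$ such that $E_j(0,0)$ is not in the spectrum of $H_0(k_j)$. None of the analytic functions $E_j(t,0)-E_i(t,k_j)$ then vanishes identically. Their zeros form a countable set, which contains every $t$ for which $H_t$ has an eigenvalue.
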